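\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sH}{\mathsf H}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title[Finite Type Invariants and Heegaard Genus Two]
{Finite Type Invariants of Integral Homology 3-Spheres Are Determined in Heegaard Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

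\begin{abstract}
We show that a rational finite type invariant of integral homology 3-spheres, of any degree, is determined by its values on the homology spheres of Heegaard genus at most two. More precisely, for $m$ prime to $30$, every homology sphere has the same finite type invariants modulo $m$, up to any given degree, as one of genus at most two. For odd $m$, genus four is enough. In particular, every polynomial relation among Ohtsuki's invariants $\lambda_n$, or among the coefficients of the LMO invariant, can be tested in genus two. Earlier constructions required a genus growing with the degree.
\end{abstract}
\maketitle

\section{Introduction}

Ohtsuki [O1] used the quantum $SU(2)$ invariants to attach a sequence of numbers $\lambda_1(M),\lambda_2(M),\dots$ to each oriented integral homology 3-sphere $M$. Lin and Wang [LW] made $\lambda_2$ computable, used it to tell surgeries on knots apart, and asked what topological information it carries. The $\lambda_n$ are now known to be integers [H2] and to be of finite type [KS] in the sense of [O2]. The rational invariants of finite type are classified by trivalent graphs, through the LMO invariant [LMO, Le].

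This classification suggests that invariants of high degree are visible only on complicated manifolds. The standard way to realize a graph with $2n$ vertices is to do surgery along an embedded copy of it, and the resulting Heegaard splitting grows with $n$. Garoufalidis and Levine [GL1] showed that the Torelli group of genus $g$ realizes all such graphs when $g\geq 5n+1$. We will prove that the genus need not grow at all.

\begin{theorem}\label{main}
Let $v$ be a finite type invariant of integral homology 3-spheres, with values in an abelian group $V$.
\begin{enumerate}
\item Suppose that $V$ has no element of order $2$, $3$ or $5$, for example $V=\Q$. If $v$ vanishes on all homology spheres of Heegaard genus at most two, then $v=0$.
\item Suppose that $V$ has no element of order $2$. If $v$ vanishes on all homology spheres of Heegaard genus at most four, then $v=0$.
\end{enumerate}
\end{theorem}

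The bound in (1) is optimal, since $S^3$ is the only homology sphere of genus less than two. Manifolds of genus two are double covers of $S^3$ branched along 3-bridge links [BH]. So two rational finite type invariants coincide as soon as they agree on the double branched covers of the 3-bridge knots of determinant one.

Theorem \ref{main} comes from an approximation theorem. Recall that the $Y_k$-equivalence of Goussarov and Habiro is generated by surgeries on connected graph claspers with $k$ trivalent vertices. The $Y_k$-equivalence classes of homology spheres form a finitely generated abelian group $\cG_k$ under connected sum [Go, H1].

\begin{theorem}\label{approx}
Let $k$ and $m$ be positive integers. If $m$ is prime to $30$, then every element of $\cG_k/m\cG_k$ is represented by a homology sphere of Heegaard genus at most two. If $m$ is odd, then every element is represented by one of genus at most four.
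\end{theorem}

\begin{corollary}\label{ohtsuki}
Given a homology sphere $M$, an integer $n$, and $m$ prime to $30$, there is a homology sphere $N$ of genus at most two such that
$$\lambda_i(N)\equiv\lambda_i(M)\pmod m\qquad\text{for } i=1,\dots,n.$$
The same holds for any finite list of integer valued finite type invariants.
\end{corollary}

It is interesting to compare this with the behavior of the whole series. The sequence $(\lambda_n)$ determines the quantum $SU(2)$ invariants [H2], and their absolute values bound the Heegaard genus from below [G]. By Theorem \ref{main}, no such bound can come from the non-vanishing of a polynomial in the $\lambda_n$.

We have not been able to treat the prime $2$ in any bounded genus. Thus the following statement, which Theorem \ref{approx} suggests, is not proved here.

\begin{conjecture}\label{conj}
There is a number $g$ such that, for every $k$, each homology sphere is $Y_k$-equivalent to one of Heegaard genus at most $g$.
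\end{conjecture}

The proof has a combinatorial part and a topological part. In Sections 2 and 3 we show that, modulo AS and IHX, every closed graph can be built by adding rungs to only four strands. We then show that two colors suffice to control these strands. In Sections 4 and 5 the two colors become the two handles of a Heegaard surface, and rungs are added by taking commutators with separating Dehn twists. The theorems above are deduced in Section 6.

Realizing graphs by commutators in the Torelli group is the idea of [GL1], which extends Morita's work on the Casson invariant [Mo]. We use it in the form developed by Habiro and Massuyeau [HM1, HM2]. The modules of diagrams with few legs were first studied systematically by Vogel [V]. The argument of Section 2 was suggested by Kostrikin's sandwich elements [K] and the Weisfeiler filtration of a Lie algebra, but uses no result about them.

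\section{Distances between legs}

Throughout, $R$ is a subring of $\Q$ containing $1/2$. A {\it diagram} is a finite graph with cyclically oriented trivalent vertices and with univalent vertices, called {\it legs}. The word ``vertex'' will always mean a trivalent one. We work modulo the AS and IHX relations [B].

For a finite set $L$, let $F(L)$ be the $R$-module generated by connected diagrams whose legs are labelled bijectively by $L$. It is graded by the number of vertices. We write $F(n)$ when $L=\{1,\dots,n\}$. The {\it strut}, an edge with no vertex, is allowed in $F(2)$.

We will use the following standard consequences of AS and IHX.

\begin{itemize}
\item {\it Invariance.} Let $K$ be a part of a diagram. Attach the end of a given edge to each of the edges leaving $K$ in turn, with the same orientation as seen from $K$. The sum of the resulting diagrams is zero. When $K$ is a single vertex, this lets us push the end of an edge across that vertex.

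\item A {\it dead end} is a connected part without legs which is joined to a vertex of the rest of the diagram by a single edge. By invariance, a diagram with a dead end is zero.

\item An {\it insertion} is a connected two-legged diagram inserted in an edge. By invariance, it may be slid across vertices, and hence to any other edge.

\item Call the third half-edge at a vertex of an embedded path a {\it branch} of the path. Exchanging two consecutive branches changes the diagram by a term in which the path has one vertex less.
\end{itemize}

\begin{definition}
A {\it weight} is an $R$-linear map $w$ from one graded piece of some $F(L)$ to an $R$-module. For legs $p\neq q$ of a diagram $D$, let $d_D(p,q)$ be the least number of vertices on a path from $p$ to $q$. Put
$$d_w(p,q)=\min\{d_D(p,q)\,;\,w(D)\neq0\},$$
which is infinite if $w=0$. A leg $q$ is {\it isolated} for $w$ if $d_w(p,q)\geq3$ for all $p\neq q$.
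\end{definition}

\begin{theorem}\label{iso}
Let $w$ be a weight with at least three legs, one of which is isolated. Then
\begin{enumerate}
\item every leg is isolated;
\item if $d_w(p,q)\geq4$ for some pair of legs, then $w=0$;
\item $w$ is alternating under permutations of the legs.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas.

\begin{lemma}\label{line}
Suppose that $d_w(p,q)\geq s$ and that $D$ contains a path from $p$ to $q$ with $s$ vertices. Then $w(D)$ is unchanged by permuting the branches of this path, and
$$w((pq)D)=(-1)^s\,w(D).$$
\end{lemma}

\begin{proof}
An exchange of consecutive branches produces an extra term with a shorter path, and $w$ kills that term. Transposing $p$ and $q$ amounts to reversing the order of the branches and the orientations of the $s$ vertices.
\end{proof}

A {\it tripod} on legs $q,a,b$ consists of a vertex, its center, and three otherwise disjoint paths from the center to $q$, $a$ and $b$.

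\begin{lemma}\label{tripod}
Let $q$ be isolated for $w$. If $D$ contains a tripod on $q,a,b$ with at most three vertices besides its center, then $w(D)=0$.
\end{lemma}

\begin{proof}
Push all branches on the arm leading to $q$ across the center. In each resulting diagram, the other two arms carry at most three branches together. So one of them, say the arm leading to $a$, carries at most one. The distance from $q$ to $a$ is then at most two.
\end{proof}

We will pull weights back along four operations on connected diagrams. Each of them increases the number of vertices.
\begin{itemize}
\item {\it Fork:} end a leg $o$ at a new vertex carrying two new legs $a,b$.
\item {\it Rung:} attach the two ends of a new edge to the legs $a$ and $b$, each oriented as in the invariance relation. This operation is denoted by $t_{ab}$.
\item {\it Graft:} take a fixed connected diagram $K$ with a distinguished leg, its root, and attach the root to the leg $p$. The other legs of $K$ become new legs.
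\item {\it Join:} end two legs $z,z'$ at a new vertex carrying a new leg $p$.
\end{itemize}
The IHX relation says that
\begin{equation}\label{ihx}
t_{ab}\,(1-(ab))=\pm\,\text{fork}\circ\text{join},
\end{equation}
where $a$ and $b$ are first joined and then forked again.

\begin{lemma}\label{ops}
Let $q$ be isolated for $w$. Let $w'$ be the composition of $w$ with one of these operations, which neither acts on $q$ nor creates it.
\begin{enumerate}
\item For a fork, $q$ is isolated for $w'$, and $d_{w'}(q,o)\geq4$.
\item For a rung, $q$ is isolated for $w'$.
\item For a graft, $q$ is isolated for $w'$, and $d_{w'}(q,p)\geq d_w(q,p)$.
\item For a join, both $d_{w'}(q,z)$ and $d_{w'}(q,z')$ are at least $d_w(q,p)-1$. If $d_w(q,p)\geq4$, then $q$ is isolated for $w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path from $q$ to a leg not involved in the operation is left unchanged. So only the legs involved need to be considered, and (4) is clear.

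In (1), a path from $q$ to $o$ with at most three vertices extends to a tripod as in Lemma \ref{tripod}. In (2), so does a path from $q$ to $a$ with at most two vertices: the center is the end of the rung on $a$, and the other end of the rung is the third vertex. The same applies to $b$.

In (3), let $s=d_w(q,p)$. A path from $q$ to $p$ with fewer than $s$ vertices has at most $s$ vertices after grafting. By Lemma \ref{line} we may move the branch carrying $K$ next to $q$. Now $q$ is attached to the root edge of $K$. By invariance, the diagram is minus the sum of the diagrams in which $q$ is attached to another leg of $K$. In each of these $q$ is at distance one from that leg, so $w$ vanishes on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
We use induction on the number of vertices, for all sets of legs at once. Let $q$ be an isolated leg.

For an insertion $I$ with at least one vertex, let $w^I(D)$ be the value of $w$ on $D$ with $I$ inserted in the leg $q$. Given any two legs, we can slide $I$ onto a third one. Hence
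\begin{equation}\label{ins}
d_{w^I}(x,y)\geq d_w(x,y)\qquad\text{for all legs } x,y,
\end{equation}
and the theorem applies to $w^I$ by induction.

(1) Let $a,b\neq q$ and $d_D(a,b)\leq2$. We must show that $w(D)=0$.

Suppose first that either $d_D(a,b)=1$, or $a$ and $b$ sit at the two ends of an edge which separates $D$. In the second case, name them so that $q$ is on the side of $a$. Then $D$ is obtained from a connected diagram $D'$ containing $q$ by a fork, followed in the second case by a graft on $b$. Let $w'$ be the pullback of $w$ along these operations. By Lemma \ref{ops}, $q$ is isolated for $w'$ and $d_{w'}(q,o)\geq4$.

If $D'$ has at least three legs, then $w'=0$ by induction. If $D'$ is a strut, then $w'(D')=0$ since $d_{D'}(q,o)=0$. Otherwise $D'$ is an insertion $I$, and $w(D)=w^I(D_0)$ for a diagram $D_0$ with $d_{D_0}(a,b)\leq2$. This is zero by (1) for $w^I$.

In the remaining case, $D=\pm t_{ab}D'$ with $D'$ connected. The weight $w\circ t_{ab}$ has an isolated leg, so it is alternating by induction. It is also symmetric in $a$ and $b$, by (\ref{ihx}) and the case just treated. As $2$ is invertible, it is zero.

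(2) By (1), both $p$ and $q$ are isolated. Given $D$, delete the leg $p$ together with its vertex.

If the result is disconnected, then $D$ is obtained by a graft on $p$ from a diagram $D'$ containing $q$. The pulled back weight $w'$ has $q$ isolated and $d_{w'}(p,q)\geq4$. As before, $w(D)=0$ if $D'$ has at least three legs or is a strut. If $D'$ is an insertion $I$, then $w(D)$ is a value of $w^I$, and $w^I=0$ by (\ref{ins}) and induction.

Therefore $w$ is determined by its pullback $w'$ along the join which creates $p$. By Lemma \ref{ops} (4) and induction, $w'$ is alternating. So $w$ is alternating in the legs other than $p$. By symmetry, it is also alternating in the legs other than $q$. Since there is a third leg, $w$ is alternating.

Lemma \ref{line} with $s=4$ now shows that $w(D)=0$ whenever $d_D(p,q)=4$. Thus $d_w(p,q)\geq5$, and so $d_{w'}(q,z)\geq4$. By induction $w'=0$, and hence $w=0$.

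(3) Let $p,q$ be any two legs. By (1), all legs are isolated for the weight $w+w\circ(pq)$. By Lemma \ref{line} with $s=3$, its distance between $p$ and $q$ is at least four. It vanishes by (2).
\end{proof}

Let $F'(n)\subset F(n)$ be the submodule generated by the diagrams in which some two legs are at distance at most two. Applying Theorem \ref{iso} to the quotient map, we get the following.

\begin{corollary}\label{sym}
If $n\geq3$, then $(1+(ij))F(n)\subset F'(n)$ for all $i\neq j$.
\end{corollary}

\section{Diagrams with at most four legs}

Let $t_{ii}$ be the operation of attaching both ends of a new edge to the leg $i$. It is an insertion, so it does not depend on $i$. We denote it by $c$. It commutes with rungs and with permutations of the legs. Invariance gives $\sum_jt_{ij}=0$ for every $i$. Solving these equations, we find
\begin{align}
&t_{12}=t_{13}=t_{23}=-c/2 &&\text{on } F(3),\label{cas3}\\
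&t_{12}+t_{13}+t_{23}=-c,\quad t_{12}=t_{34},\quad t_{13}=t_{24},\quad t_{23}=t_{14}&&\text{on }F(4).\label{cas4}
\end{align}

Let $\sY\in F(3)$ be the diagram with one vertex. For $\kappa\in F(3)$, we write $\kappa([i,j],k,l)\in F(4)$ for the result of forking its first leg into $i,j$ and naming its other legs $k,l$. Put
$$\sH=\sY([2,3],1,4).$$
Let $\cU$ be the smallest submodule of $F(4)$ which contains $\sH$ and is stable under the symmetric group $S_4$ and all $t_{ij}$. For $D,D'\in F(4)$, let $\langle D,D'\rangle\in F(0)$ be obtained by gluing the legs with equal labels.

\begin{proposition}\label{four}
We have $F'(4)\subset\cU$. Every closed connected diagram with at least four vertices lies in $\langle\sH,\cU\rangle$.
\end{proposition}

We first deal with three legs. Let $J:F(4)\to F(3)$ be the join of the legs $3$ and $4$.

\begin{lemma}\label{three}
Every element of $F(3)$ is alternating. Every diagram in $F(3)$ with more than one vertex lies in $J(F'(4))$.
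\end{lemma}

\begin{proof}
A nonzero generator of $F'(3)$ is either a rung on a connected diagram, or the fork of a two-legged diagram $I$. Indeed, a separating rung would produce a dead end. A nonzero $I$ is either a strut or the join of a connected diagram. So (\ref{ihx}) and (\ref{cas3}) give
$$F'(3)\subset R\,\sY+cF(3).$$
For a transposition $s$ we have $(1+s)\sY=0$ and $(1+s)^2=2(1+s)$. Hence Corollary \ref{sym} gives $(1+s)F(3)\subset c\,(1+s)F(3)$. The first assertion follows by induction on the number of vertices.

For the second, let $w$ be the quotient map to $F(3)/J(F'(4))$ in a degree greater than one. A fork followed by $J$ is $\pm c$, so $w$ kills $F'(3)$, and all legs are isolated. Suppose that $d_D(1,3)=3$, and delete the leg $3$ with its vertex. If the result is connected, it has two legs at distance two, so $D\in J(F'(4))$. If not, then either $D$ has a dead end, or $D$ is $\sY$ with insertions. Sliding the insertions onto one leg puts $D$ in $F'(3)$. Thus $d_w(1,3)\geq4$, and $w=0$ by Theorem \ref{iso}.
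\end{proof}

\begin{proof}[Proof of Proposition \ref{four}]
We use induction on the number of vertices. A four-legged diagram with a separating rung either has a dead end, or is a tree with insertions, which can be slid onto one leg. So, up to permutations, $F'(4)$ is generated by forks of diagrams $\kappa\in F(3)$ and by the diagrams $t_{34}D$ with $D\in F(4)$.

A fork of $\sY$ lies in $\cU$. Any other $\kappa$ is $J(D)$ with $D\in F'(4)$, and then its fork is $\pm t_{34}(1-(34))D$. This lies in $\cU$ because $D$ has fewer vertices. Next,
$$2\,t_{34}D=t_{34}(1+(34))D+t_{34}(1-(34))D.$$
The first term lies in $\cU$ by Corollary \ref{sym} and induction. The second is a fork, by (\ref{ihx}). This proves $F'(4)\subset\cU$.

A closed diagram with a separating edge has a dead end, so it is zero. From any other closed connected diagram, deleting a vertex leaves a connected diagram in $F(3)$. If this has more than one vertex, it is $J(D)$ with $D\in\cU$. Putting the vertex back gives the pairing of $D$ with a permutation of $\pm\sH$.
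\end{proof}

The Klein four-group fixes $\sH$, is normal in $S_4$, and commutes with the $t_{ij}$ by (\ref{cas4}). So it acts trivially on $\cU$. Put
$$e=\tfrac12(1+(12)),\qquad E=e\,\cU,\qquad h=e\,\sH.$$
Elements of $E$ are fixed by both $(12)$ and $(34)$. We define two operators on $E$:
$$P=e\circ(23),\qquad C=c+t_{12}.$$
These are the operators that will be available in genus two.

\begin{proposition}\label{two}
Assume that $1/30\in R$. Then $E$ is the smallest submodule containing $h$ and stable under $P$ and $C$. Moreover, $\langle\sH,\cU\rangle=\langle\sH,E\rangle$.
\end{proposition}

\begin{proof}
Let $U$ be this smallest submodule. Consider first an element of the form $\varphi=\kappa([2,3],1,4)$ with $\kappa\in F(3)$. It lies in $\cU$. Since $\kappa$ is alternating, its invariance gives
$$\kappa([2,3],1,4)+\kappa([3,1],2,4)+\kappa([3,4],1,2)=0.$$
The last term equals $\kappa([1,2],3,4)$, because the Klein four-group acts trivially. This yields the first of the two identities
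\begin{equation}\label{fork}
(1-(23))\,e\varphi=\tfrac32\,\varphi,\qquad t_{23}\varphi=-\tfrac12\,c\varphi.
\end{equation}
The second is (\ref{cas3}) applied to the vertex of the fork.

For $u\in E$, put $\varphi_u=t_{23}(1-(23))u$. By (\ref{ihx}) it has the form just considered. Conjugation by $(13)$ turns $t_{12}e$ into $\frac12t_{23}(1+(23))$, and $e(13)u=Pu$. Therefore
\begin{equation}\label{t23}
t_{23}u=(13)\,t_{12}Pu+\tfrac12\varphi_u.
\end{equation}
Since $t_{13}u=(12)t_{23}u$, Formula (\ref{cas4}) reads $Cu+2e\,t_{23}u=0$. That is,
\begin{equation}\label{key}
Cu+2Pt_{12}Pu+e\varphi_u=0.
\end{equation}

Take $u=h$. By (\ref{fork}) we have $Ph=-\frac12h$ and $e\varphi_h=-\frac34ch$. Substituting these, and $t_{12}=C-c$, into (\ref{key}), we obtain
\begin{equation}\label{five}
Ch-PCh=\tfrac54\,ch.
\end{equation}
So $ch\in U$. As $c$ commutes with $P$ and $C$, it preserves $U$, and therefore so does $t_{12}$. By (\ref{key}), $e\varphi_u\in U$ for every $u\in U$.

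Let $\cU'$ be the span of the $S_4$-translates of $U$. By (\ref{fork}), it contains $\sH$ and $\varphi_u$ for all $u\in U$. By (\ref{t23}) and (\ref{cas4}), it contains $t_{ij}U$ for all $i,j$. Hence it is stable under all $t_{ij}$, and $\cU'=\cU$. For $\sigma\in S_4$ and $u\in U$, the element $e\sigma u$ is either $u$ or $Pu$. So $E=e\,\cU'=U$.

Finally, $\langle\sH,\sigma u\rangle=\langle e\sigma^{-1}\sH,u\rangle$, and $e\sigma^{-1}\sH$ is either $0$ or $\pm h$. Since $\langle h,u\rangle=\langle\sH,u\rangle$, the last assertion follows.
\end{proof}

\section{Homology cylinders and separating twists}

Let $\Sigma$ be a genus $g$ Heegaard surface of $S^3$ with a disk removed. Let $H=H_1(\Sigma;\Z)$, with intersection form $\omega$. Then $H=A\oplus B$, where $A$ and $B$ are generated by the meridians $a_1,\dots,a_g$ of the lower handlebody and $b_1,\dots,b_g$ of the upper one. We take $\omega(a_i,b_j)=\delta_{ij}$.

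Let $\cC$ be the monoid of homology cylinders over $\Sigma$. It contains the Torelli group. Let $Y_k\cC$ consist of the cylinders which are $Y_k$-equivalent to the trivial one. Each $\cC/Y_l$ is a group, and commutators make $\bigoplus_kY_k\cC/Y_{k+1}$ a graded Lie ring with an action of $Sp(H)$ [Go, H1]. For $g=0$ we get the monoid $\cS$ of homology spheres, and $\cG_k=\cS/Y_k$.

Let $\cA$ be the $R$-module generated by diagrams without struts, connected or not, whose legs are colored linearly by $H$ and are totally ordered by height. Besides AS and IHX there is one more relation. Exchanging the heights of two consecutive legs, colored $x$ and $y$, changes the diagram by $\omega(x,y)$ times the diagram in which these legs are glued. (The sign convention here will not matter.) The product $XX'$ places $X$ above $X'$. The connected diagrams span a Lie subalgebra $\cA^c$, graded by the number of vertices.

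We summarize the known results that we need.

\begin{theorem}\label{known}
\begin{enumerate}
\item {\em ([H1, HM1, HM2]; see also [FMS])} For $k\geq2$, clasper surgery defines $Sp(H)$-equivariant surjections
$$\psi:\cA^c_k\longrightarrow(Y_k\cC/Y_{k+1})\otimes R$$
which are compatible with Lie brackets. The clasper of a diagram has one leaf for each leg. The leaves represent the colors, and lie in levels of $\Sigma\times[0,1]$ ordered by height.
\item {\em ([MM2, GL2])} The map $\psi$ is an isomorphism for $k=2$, and the tree part of its inverse is, up to sign, the second Johnson homomorphism.
\item {\em ([H1, MM2])} Two homology spheres are $Y_3$-equivalent if and only if they have the same Casson invariant.
\end{enumerate}
\end{theorem}

For $x,y,x',y'\in H$, take the tree with the legs $x,y$ at one vertex and $x',y'$ at the other. Orient the vertices by $(x,y,\text{middle edge})$ and $(x',y',\text{middle edge})$, and order the legs as $x,y,x',y'$ from top to bottom. Gluing two legs at the same vertex gives zero, so this element of $\cA^c_2$ depends only on $x\wedge y$ and $x'\wedge y'$. We denote it by $(x\wedge y\,|\,x'\wedge y')$, and extend the notation bilinearly.

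For a unimodular sublattice $W\subset H$ with symplectic basis $(x_i,y_i)$, let $\omega_W=\sum x_i\wedge y_i$. Every such $W$ is the homology of a subsurface bounded by a separating curve. Let $\theta$ be the theta graph.

\begin{lemma}\label{twist}
Let $T$ be the Dehn twist along a separating curve bounding a subsurface with homology $W$. Then $T^2\in Y_2\cC$, and its class is $\psi(\pm(\omega_W|\omega_W)+r\theta)$ for some $r\in R$.
\end{lemma}

\begin{proof}
The $Y_2$-equivalence is classified by the first Johnson homomorphism and the Birman--Craggs homomorphisms [MM1]. All of them vanish on $T^2$. By Morita's formula [Mo], the second Johnson homomorphism of $T^2$ is the tree $\pm(\omega_W|\omega_W)$. So $\psi^{-1}(T^2)\mp(\omega_W|\omega_W)$ is a combination of $\theta$ and of one-loop diagrams with two legs. Modulo $\theta$, these form a copy of $S^2H\otimes R$ [MM2]. Our element is fixed by $Sp(W)\times Sp(W^\perp)$, which has no nonzero fixed vector in $S^2H\otimes R$.
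\end{proof}

Call a diagram {\it normal} if its colors are among the $a_i,b_i$ and all its $b$-legs lie above all its $a$-legs. As for the Weyl algebra, normal ordering identifies $\cA$ with the module of unordered diagrams colored by the $a_i,b_i$, and $\cA^c$ with its connected part [HM1, MM2]. Let $\cl(X)$ be the part of $X$ without legs in this normal form.

The diagrams whose lowest leg is colored in $A$ span a left ideal of $\cA$. The quotient $\cF$ is the module of diagrams colored by $B$, and we write $1\in\cF$ for the empty diagram. A diagram acts on $\cF$ leg by leg, from the bottom up: a $b$-leg is kept, and an $a_i$-leg is glued in all possible ways to a $b_i$-leg below it. Note that $\cl(X)$ is the part of $X\cdot1$ without legs.

For $Z\in\cC$, let $S(Z)$ be the homology sphere obtained by inserting $Z$ along $\Sigma\subset S^3$. If $f$ is in the Torelli group, then $S(f)$ has Heegaard genus at most $g$.

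\begin{lemma}\label{close}
Let $k\geq2$. If $Z\in Y_k\cC$ and $Z'\in\cC$, then $S(Z'Z)$ is $Y_{k+1}$-equivalent to $S(Z')\,\#\,S(Z)$. The resulting homomorphism
$$S:(Y_k\cC/Y_{k+1})\otimes R\longrightarrow(Y_k\cS/Y_{k+1})\otimes R$$
sends $\psi(X)$ to $\psi(\cl(X))$.
\end{lemma}

\begin{proof}
The cylinder $Z$ is obtained by surgery on claspers of degree $k$, and $Z'$ by surgery on claspers of degree one. A crossing change between a clasper of degree $k$ and one of degree one preserves the $Y_{k+1}$-equivalence class [GGP, H1]. So the two families can be separated in $S^3$, which gives the first assertion.

Consider a connected normal diagram with at least one leg. Either its lowest leg is some $a_i$, or its highest leg is some $b_i$. The corresponding leaf bounds a meridian disk of a handlebody. This disk induces the framing of the leaf and misses the rest of the clasper, so the surgery does not change $S^3$. Hence only $\cl(X)$ contributes.
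\end{proof}

\section{Realization of graphs in genus two}

Let $\Gamma$ be the group generated by the squares of the separating Dehn twists of $\Sigma$, and let $\Gamma_n$ be the $n$-th term of its lower central series. Then $\Gamma_n\subset Y_{2n}\cC$.

\begin{theorem}\label{real}
Suppose that either $g=2$ and $R=\Z[\frac1{30}]$, or $g=4$ and $R=\Z[\frac12]$. For every $n\geq2$, the homology spheres $S(f)$ with $f\in\Gamma_n$ span $(Y_{2n}\cS/Y_{2n+1})\otimes R$ over $R$.
\end{theorem}

\begin{proof}
Let $\fk\subset\cA^c$ be the graded Lie subalgebra generated by $\theta$ and all the $(\omega_W|\omega_W)$. The element $\theta$ is central. So by Lemma \ref{twist} and Theorem \ref{known} (1), $\psi(\fk_{2n})$ is spanned by classes of elements of $\Gamma_n$ when $n\geq2$. By Lemma \ref{close}, and the surjectivity of $\psi$ in genus zero, it is enough to show that $\cl(\fk)$ contains every closed connected diagram with at least four vertices.

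Consider the submodule $\fk\cdot1\subset\cF$. It has two stability properties.
\begin{enumerate}
\item[(a)] It is stable under $GL(B)$. Indeed, an automorphism of $B$ extends to a symplectic automorphism of $H$ preserving $A$, and this preserves $\fk$.
\item[(b)] It is stable under every $Q\in\fk$ with $Q\cdot1=0$, since then
$$Q\cdot(X\cdot1)=[Q,X]\cdot1.$$
\end{enumerate}
We will show that the required closed diagrams lie in $\fk\cdot1$, and hence in $\cl(\fk)$.

\medskip
{\it Genus two.} For $s\in\Z$, let $W$ have the symplectic basis $(a_1+sb_2,\,b_1)$. Then $(\omega_W|\omega_W)$ is a quadratic polynomial in $s$, and its leading coefficient lies in $\fk$. Doing the same with the basis $(a_1,\,b_1+sa_2)$, and also taking $s=0$, we see that $\fk$ contains
$$Q_+=(b_1\wedge b_2\,|\,b_1\wedge b_2),\qquad Q_-=(a_1\wedge a_2\,|\,a_1\wedge a_2),$$
$$Q_0=(b_1\wedge a_1\,|\,b_1\wedge a_1).$$
Both $Q_-$ and $Q_0$ annihilate $1$.

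For $u\in E$, let $\chi(u)\in\cF$ be obtained by coloring the legs $1,2$ with $b_1$ and the legs $3,4$ with $b_2$. Let $U$ be the module of those $u\in E$ for which $\chi(u)\in\fk\cdot1$. It contains $h$, because $\chi(h)=Q_+\cdot1$.

Each vertex of $Q_0$ attaches one end of the middle edge to a leg colored $b_1$, in all possible ways. Therefore
$$Q_0\cdot\chi(u)=\chi\big((t_{11}+2t_{12}+t_{22})u\big)=2\,\chi(Cu).$$
By (b), $U$ is stable under $C$.

Let $\delta$ be the operator on $\cF$ which recolors one $b_2$-leg by $b_1$ in all possible ways, and let $\delta'$ do the opposite. On diagrams with four legs we have $\delta^5=0$, and $\exp\delta$ is the action of the substitution $b_2\mapsto b_2+b_1$. So there $\delta$ is a polynomial in this substitution, with coefficients in $\Z[\frac16]$. The same holds for $\delta'$. By (a), both operators preserve the four-legged elements of $\fk\cdot1$. Of the six terms of $\delta'\delta\,\chi(u)$, two restore the original coloring, and four exchange a $b_1$-leg with a $b_2$-leg. Thus
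$$\delta'\delta\,\chi(u)=\chi(2u+4Pu),$$
and $U$ is stable under $P$.

By Proposition \ref{two}, $U=E$. Using (b) once more, $\fk\cdot1$ contains
$$Q_-\cdot\chi(u)=4\,\langle\sH,u\rangle$$
for every $u\in E$. Propositions \ref{four} and \ref{two} finish this case.

\medskip
{\it Genus four.} Let $W$ and $W'$ be orthogonal unimodular sublattices. Comparing $W\oplus W'$ with $W$ and $W'$ shows that $(\omega_W|\omega_{W'})\in\fk$. Take the bases $(a_1+sb_2,\,b_1)$ and $(a_3+sb_4,\,b_3)$, and then the bases $(a_1,\,b_1+sa_2)$ and $(a_3,\,b_3+sa_4)$. The coefficients of $s^2$ give the first two of the following elements of $\fk$, and two coordinate planes give the third:
$$(b_1\wedge b_2\,|\,b_3\wedge b_4),\qquad(a_1\wedge a_2\,|\,a_3\wedge a_4),\qquad(b_1\wedge a_1\,|\,b_2\wedge a_2).$$

Map $F(4)$ to $\cF$ by coloring the leg $i$ with $b_i$. The first element sends $1$ to a permutation of $\sH$. The third acts as $t_{12}$, and $GL(B)$ provides all permutations. So the image of $\cU$ lies in $\fk\cdot1$. Applying the second element, we get $\langle\sH,\cU\rangle\subset\fk\cdot1$. Proposition \ref{four} finishes the proof.
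\end{proof}

\noindent{\it Remark:} In genus $g\geq3$, the square of a separating twist lies in the commutator subgroup of the Torelli group [J]. After stabilization, our elements of $\Gamma_n$ therefore lie in the $2n$-th term of the lower central series of the Torelli group. So for $n\geq2$, the hypothesis $g\geq5n+1$ in the surjectivity theorem of [GL1] can be replaced by $g\geq3$.

\section{Finite type invariants}

We begin with the approximation theorem.

\begin{proof}[Proof of Theorem \ref{approx}]
Take $g$ and $R$ as in Theorem \ref{real}, according to the case, and assume $k\geq3$. Then $G=\cG_k/m\cG_k$ is an $R$-module, and each of its subgroups is a submodule. Let $G_j\subset G$ be the image of $Y_j\cS$, so that $G_k=0$. Fix a homology sphere $M$. We show by induction on $j\geq3$ that there is an element $f$ of the Torelli group with
$$M-S(f)\in G_j.$$

The union of two fibers of the trefoil is a genus two Heegaard surface of $S^3$. So $\Sigma$ contains a separating curve which is a trefoil. If $T$ is the twist along it, then $S(T^r)$ is a $\pm1/r$-surgery on the trefoil. These manifolds realize every value of the Casson invariant. By Theorem \ref{known} (3), this settles $j=3$.

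Suppose that $f$ has been found for $j$. The group $G_j/G_{j+1}$ is a quotient of $(Y_j\cS/Y_{j+1})\otimes R$. If $j$ is odd it is zero, since a closed diagram has an even number of vertices. If $j=2n$, then $f'\mapsto S(f')$ is a homomorphism $\Gamma_n\to G_j/G_{j+1}$ by Lemma \ref{close}, and it is onto by Theorem \ref{real}. Choose $f'$ mapping to $M-S(f)$. By Lemma \ref{close} again, $M-S(ff')\in G_{j+1}$.
\end{proof}

An invariant has {\it degree at most $k$} if its alternating sum over the surgeries on all subfamilies of $k+1$ disjoint claspers of degree one always vanishes. For values in a group without $2$-torsion, this gives the same class of finite type invariants as Ohtsuki's definition [GGP].

\begin{lemma}\label{poly}
Let $v$ have degree at most $k$. Then the values of $v$ generate a finitely generated group. If this group is killed by $m$, then $v$ factors through $\cG_{k+1}/m^N\cG_{k+1}$ for some $N$.
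\end{lemma}

\begin{proof}
The invariant $v$ is constant on $Y_{k+1}$-equivalence classes [Go, H1]. So it extends linearly to the group ring $\Z[\cG_{k+1}]$. Let $I$ be the augmentation ideal. Every homology sphere is obtained from $S^3$ by surgery on claspers of degree one, so every element of $I^{k+1}$ is a combination of alternating sums as above. Thus $v$ factors through $\Z[\cG_{k+1}]/I^{k+1}$, which is a finitely generated abelian group.

For large $N$, the binomial coefficients $\binom{m^N}{i}$ with $1\leq i\leq k$ are divisible by $m$. Writing the group multiplicatively, we then have
$$x^{m^N}-1=\sum_{i\geq1}\binom{m^N}{i}(x-1)^i\in m\,\Z[\cG_{k+1}]+I^{k+1}$$
for all $x\in\cG_{k+1}$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $v(M)\neq0$. By Lemma \ref{poly} we may assume that $V$ is finitely generated. Then some homomorphism $\pi:V\to\Z/m$ has $\pi(v(M))\neq0$, with $m$ prime to $30$ in case (1) and $m$ odd in case (2). By Lemma \ref{poly} and Theorem \ref{approx}, the invariant $\pi\circ v$ takes the same nonzero value on a homology sphere of genus at most two in case (1), and at most four in case (2).
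\end{proof}

Corollary \ref{ohtsuki} follows in the same way, by applying Lemma \ref{poly} to the given list of invariants reduced modulo $m$.

\section{Some problems}

We close with three questions that our method leaves open.

\medskip
\noindent{\bf Problem 1:} Can the small primes be removed? The prime $2$ enters Theorem \ref{iso} where a weight which is both symmetric and alternating is declared to be zero. Conjecture \ref{conj} would need a substitute for this step. The primes $3$ and $5$ are needed only in genus two; see (\ref{fork}) and (\ref{five}). Do homology spheres of genus two satisfy additional congruences at these two primes?

\medskip
\noindent{\bf Problem 2:} Is there a number $b$ such that every rational Vassiliev invariant is determined by its values on the knots of bridge number at most $b$? Diagrams for knots have arbitrarily many legs, so Proposition \ref{four} does not apply.

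\medskip
\noindent{\bf Problem 3:} Our results concern finitely many degrees at a time. They do not decide whether a homology sphere other than $S^3$ can have all $\lambda_n$ equal to zero, or a convergent series $\sum\lambda_n(t-1)^n$; compare Problem 3 of [LW]. Can these questions be answered for manifolds of genus two?

\begin{thebibliography}{LMO}

\bibitem[B]{B} D. Bar-Natan, {\em On the Vassiliev knot invariants,} Topology, {\bf 34}(1995).
\bibitem[BH]{BH} J. Birman and H. Hilden, {\em Heegaard splittings of branched coverings of $S^3$,} Trans. Amer. Math. Soc., {\bf 213}(1975).
\bibitem[FMS]{FMS} Q. Faes, G. Massuyeau and M. Sato, {\em On the Sp-structure of the torsion of the Lie algebra of homology cylinders,} arXiv:2609.26409.
\bibitem[G]{G} S. Garoufalidis, {\em Applications of quantum invariants in low dimensional topology,} Topology, {\bf 37}(1998).
\bibitem[GGP]{GGP} S. Garoufalidis, M. Goussarov and M. Polyak, {\em Calculus of clovers and finite type invariants of 3-manifolds,} Geom. Topol., {\bf 5}(2001).
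\bibitem[GL1]{GL1} S. Garoufalidis and J. Levine, {\em Finite type 3-manifold invariants and the structure of the Torelli group I,} Invent. Math., {\bf 131}(1998).
\bibitem[GL2]{GL2} S. Garoufalidis and J. Levine, {\em Tree-level invariants of three-manifolds, Massey products and the Johnson homomorphism,} Proc. Sympos. Pure Math., {\bf 73}(2005).
\bibitem[Go]{Go} M. Goussarov, {\em Finite type invariants and $n$-equivalence of 3-manifolds,} C. R. Acad. Sci. Paris, {\bf 329}(1999).
\bibitem[H1]{H1} K. Habiro, {\em Claspers and finite type invariants of links,} Geom. Topol., {\bf 4}(2000).
\bibitem[H2]{H2} K. Habiro, {\em A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres,} Invent. Math., {\bf 171}(2008).
\bibitem[HM1]{HM1} K. Habiro and G. Massuyeau, {\em Symplectic Jacobi diagrams and the Lie algebra of homology cylinders,} J. Topol., {\bf 2}(2009).
\bibitem[HM2]{HM2} K. Habiro and G. Massuyeau, {\em From mapping class groups to monoids of homology cobordisms: a survey,} Handbook of Teichm\"uller theory, vol. III, Eur. Math. Soc., 2012.
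\bibitem[J]{J} D. Johnson, {\em The structure of the Torelli group III,} Topology, {\bf 24}(1985).
\bibitem[K]{K} A. I. Kostrikin, Around Burnside, Springer-Verlag, 1990.
\bibitem[KS]{KS} A. Kricker and B. Spence, {\em Ohtsuki's invariants are of finite type,} J. Knot Theory Ramifications, {\bf 6}(1997).
\bibitem[Le]{Le} T. T. Q. Le, {\em An invariant of integral homology 3-spheres which is universal for all finite type invariants,} Amer. Math. Soc. Transl. Ser. 2, {\bf 179}(1997).
\bibitem[LMO]{LMO} T. T. Q. Le, J. Murakami and T. Ohtsuki, {\em On a universal perturbative invariant of 3-manifolds,} Topology, {\bf 37}(1998).
\bibitem[LW]{LW} X.-S. Lin and Z. Wang, {\em On Ohtsuki's invariants of integral homology 3-spheres, I,} preprint, September 1995.
\bibitem[MM1]{MM1} G. Massuyeau and J.-B. Meilhan, {\em Characterization of $Y_2$-equivalence for homology cylinders,} J. Knot Theory Ramifications, {\bf 12}(2003).
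\bibitem[MM2]{MM2} G. Massuyeau and J.-B. Meilhan, {\em Equivalence relations for homology cylinders and the core of the Casson invariant,} Trans. Amer. Math. Soc., {\bf 365}(2013).
\bibitem[Mo]{Mo} S. Morita, {\em Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I,} Topology, {\bf 28}(1989).
\bibitem[O1]{O1} T. Ohtsuki, {\em A polynomial invariant of integral homology 3-spheres,} Math. Proc. Camb. Phil. Soc., {\bf 117}(1995).
\bibitem[O2]{O2} T. Ohtsuki, {\em Finite type invariants of integral homology 3-spheres,} J. Knot Theory Ramifications, {\bf 5}(1996).
\bibitem[V]{V} P. Vogel, {\em Algebraic structures on modules of diagrams,} J. Pure Appl. Algebra, {\bf 215}(2011).

\end{thebibliography}
\end{document}
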